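\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\ch{\mathrm{ch}}
\def\gr{\mathrm{gr}}
\def\ord{\operatorname{ord}}
\def\sgn{\operatorname{sgn}}
\def\ev{\mathrm{ev}}
\def\coev{\mathrm{coev}}
\def\KL{\mathrm{KL}}
\def\Tilt{\mathrm{Tilt}}
\def\g{\mathfrak{g}}
\def\gh{\widehat{\mathfrak{g}}}
\def\osp{\mathfrak{osp}_{1|2n}}
\def\so{\mathfrak{so}_{2n+1}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\one{\mathbf{1}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cY{\mathcal{Y}}

\title{The Kazhdan-Lusztig category of $\osp$ at all non-critical levels}
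\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Kazhdan-Lusztig category of $\osp$, as a braided monoidal category, at every non-critical level. At every negative rational shifted level it is equivalent to the category of finite-dimensional non-spinorial modules for Lusztig's quantum group of $\so$ at a root of unity. At every positive rational shifted level its projective objects are equivalent to the quantum tilting modules. In the latter case the ordinary modules of the simple affine vertex operator superalgebra form the semisimplification of the tilting category, whether or not the level is admissible. The same results hold for non-spinorial modules of affine $\so$. This extends the theorem of Creutzig, McRae and Yang from irrational levels to all non-critical levels, and gives mixed kernel VOAs at positive rational shifted levels.
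\end{abstract}

\tableofcontents

\section{Introduction}

A Kazhdan-Lusztig correspondence identifies a braided category of modules for an affine vertex operator (super)algebra with a category built from a quantum group. What is known depends on the shifted level $\kappa$.
\begin{enumerate}
\item For simply-laced Lie algebras and $\kappa\notin\QQ_{\geq0}$, apart from some small levels, the correspondence is due to Kazhdan and Lusztig \cite{KL}. In other types it is stated in \cite{Lu2} for large numerators of $\kappa$, and further cases are announced in \cite{LW}.
\item For $\kappa\in\QQ_{>0}$ and $\mathfrak{sl}_2$, McRae and Yang \cite{MY} identify the projective modules of the universal affine vertex operator algebra (VOA) with tilting modules. They ask what happens in higher rank.
\item For simple affine VOAs, Finkelberg \cite{Fi} treats positive integral levels. Liu and Wang \cite{LW} treat admissible levels in types $A$, $D$, $E$, and in other types assuming the correspondence at shifted level $-\kappa$.
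\item For $\osp$, there is a braided tensor category when $\kappa\notin\QQ_{\geq0}$ \cite{AALY}, and a fusion category for the simple quotient at admissible levels \cite{CGL}. Creutzig, McRae and Yang \cite{CMY} prove the correspondence for $\kappa\notin\QQ$.
\end{enumerate}
The proof in \cite{CMY} uses a classification of semisimple categories \cite{TW}, and semisimplicity usually fails at rational levels. We take the irrational case as input and treat all remaining non-critical levels.

\subsection{The main result}

Let $n\geq1$ and let $\g$ be $\osp$ or $\so$. For a level $k$ with $\kappa\neq0$, define $\kappa$ and $q=e^{\pi i/\kappa}$, and choose $\zeta$, by
\[
\kappa=2k+2n+1,\quad \zeta^2=-q\quad(\g=\osp),\qquad\qquad \kappa=k+2n-1,\quad\zeta^2=q\quad(\g=\so).
\]
Let $\KL_k$ stand for $\KL_k^{\rm ev}(\osp)$ or $\KL_k^{\rm ns}(\so)$. Its objects are the finitely generated grading-restricted generalized modules for the universal affine algebra $V_k=V_k(\g)$ which are even, respectively non-spinorial (see Section \ref{sec:finite}). Its Weyl modules $M_k(\lambda)$ and their simple quotients $L_k(\lambda)$ are labeled by the set $P^+$ of partitions with at most $n$ parts.

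Let $\cC_\zeta$ be the category of finite-dimensional non-spinorial weight modules for Lusztig's divided power form of $U_\zeta(\so)$. It contains Weyl, dual Weyl and indecomposable tilting modules $\Delta(\lambda)$, $\nabla(\lambda)$, $T(\lambda)$ for $\lambda\in P^+$. Write $\Tilt_\zeta$ for its subcategory of tilting modules. The passage between $U_\zeta(\so)$ and $U_{-\zeta^2}(\osp)$ in \cite{ZhR} respects divided powers \cite{CFLW}. So we use $\cC_\zeta$ as our model for the category $\cC^{\rm ev}_{-\zeta^2}(\osp)$ of even modules of the quantum supergroup at roots of unity.

\begin{theorem}\label{thm:main}
Let $\kappa\neq0$. The vertex algebraic tensor product makes $\KL_k$ a braided monoidal category, and:
\begin{enumerate}
\item If $\kappa\notin\QQ_{>0}$, there is a braided tensor equivalence $\cC_\zeta\cong\KL_k$ sending $\Delta(\lambda)$ to $M_k(\lambda)$. In particular $\KL_k$ is rigid.
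\item If $\kappa\in\QQ_{>0}$, then $\KL_k$ has enough projectives, and these are exactly its rigid objects. There is a braided monoidal equivalence from $\Tilt_\zeta$ to the projective objects which sends $T(\lambda)$ to the projective cover of $L_k(\lambda)$. It identifies $\KL_k$ with the category of finitely generated $\Tilt_\zeta$-modules.
\item If $\kappa\in\QQ_{>0}$, there is an exact, essentially surjective braided monoidal functor $\KL_k\to\cC_\zeta$ sending $M_k(\lambda)$ to $\nabla(\lambda)$. It is an equivalence if $\zeta^2=1$. If $\zeta^2\neq1$, then $\KL_k$ is not rigid, so no monoidal equivalence exists.
\end{enumerate}
\end{theorem}

Here a module over a linear category is a contravariant linear functor to vector spaces, and it is finitely generated if it is a quotient of a representable functor. Part 3 shows that the range of levels in part 1 cannot be enlarged, except to the semisimple cases $\zeta^2=1$. We do not claim that objects of $\KL_k$ have finite length when $\kappa\in\QQ_{>0}$.

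\begin{corollary}\label{cor:main}
Suppose $\kappa=2k+2n+1$ and $\kappa'=\ell+2n-1$ are non-zero and
\[
\frac1\kappa\equiv\frac1{\kappa'}+1\pmod{2\ZZ}.
\]
If they are rational, suppose also that they have the same sign. Then there is a braided monoidal equivalence $\KL_k^{\rm ev}(\osp)\cong\KL_\ell^{\rm ns}(\so)$ matching Weyl modules with the same label.
\end{corollary}

To prove Theorem \ref{thm:main} we deform the level, so that the affine and quantum categories become two integral forms of one semisimple category. We compare the forms by letting both act on Verma modules of generic highest weight, which remain semisimple at a rational level. A morphism between tensor powers of the vector module then becomes a matrix indexed by lattice paths. The morphism is regular at the rational level exactly when its matrix is, and we show that this condition is the same on the two sides. Rigidity follows at the end.

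Several ingredients are borrowed. Deforming the level and constructing tensor products from coinvariants are ideas of \cite{KL}. The action on generic Verma modules is the exchange construction of \cite{EV}, and path bases for affine braid groups appear in \cite{OR}. The relation between tilting modules and positive level projectives goes back to \cite{So}. For VOAs, the existence of the monoidal structure is also covered by \cite{Hu}.

\subsection{Application to simple quotients and mixed kernel VOAs}

Let $L_k=L_k(0)$ be the simple quotient of $V_k$. Let $\overline{\Tilt}_\zeta$ be the quotient of $\Tilt_\zeta$ by negligible morphisms.

\begin{theorem}\label{thm:simple}
For every $\kappa\in\QQ_{>0}$, the category of $L_k$-modules in $\KL_k$ is semisimple and braided tensor equivalent to $\overline{\Tilt}_\zeta$. Its simple objects are the $L_k(\lambda)$ for which $T(\lambda)$ has non-zero quantum dimension, and $L_k(\lambda)$ corresponds to $T(\lambda)$.
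\end{theorem}

No admissibility is assumed. Combined with the gluing theorem of \cite{CMY}, this yields mixed kernel VOAs extending $L_k(\osp)\otimes L_\ell(\so)$; see Corollary \ref{cor:kernel}.

\section{The Lie superalgebras, the quantum group, and their representations}\label{sec:finite}

Let $Q=\bigoplus_{i=1}^n\ZZ\epsilon_i$ with the $\epsilon_i$ orthonormal. We scale the invariant form of $\g$ accordingly, so that the shifted level is $\kappa$. For $\mathfrak{so}_3$ this fixes the meaning of $k$. A module is non-spinorial if its weights lie in $Q$. An $\osp$-module is even if each vector of weight $\sum\mu_i\epsilon_i$ has parity $\sum\mu_i$. We only consider such modules, and sign factors are understood throughout.

Let $W$ be the Weyl group of type $B_n$, and set
\[
\rho=\sum_i(n-i+\tfrac12)\epsilon_i,\qquad C(\lambda)=(\lambda,\lambda+2\rho).
\]
Then $C$ is even on $Q$. Its two smallest values on $P^+$ are taken only at $0$ and at $\epsilon_1$. Write $E(\lambda)$ for the simple finite-dimensional $\g$-modules and $Z(\lambda)$ for the Verma modules. Finite-dimensional modules are completely reducible, and for both choices of $\g$ \cite{RS},
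\begin{equation}\label{eq:weyl}
\ch\,E(\lambda)=\sum_{\sigma\in W}\sgn(\sigma)\,\ch\,Z(\sigma(\lambda+\rho)-\rho).
\end{equation}
The module $M_k(\lambda)$ has lowest conformal weight $C(\lambda)/2\kappa$.

We use the following as our starting point.

\begin{theorem}[{\cite[Theorem 1.1]{CMY}}]\label{thm:irr}
If $\kappa\notin\QQ$, there is a braided tensor equivalence $\cC_\zeta\cong\KL_k$ sending $\Delta(\lambda)$ to $M_k(\lambda)$.
\end{theorem}

From now on $k$ is a fixed level with shifted level $\kappa_0\in\QQ\setminus\{0\}$ and quantum parameter $\zeta_0$. Let $R=\CC\{t\}$ be the ring of convergent power series, $K$ its fraction field, and $\ord$ its valuation. We regard $\kappa=\kappa_0+t$, $q$ and $\zeta$ as elements of $R$. For an $R$-module $X$ put $\overline X=X/tX$ and $X_K=X\otimes_RK$.

Fix a weight $\lambda_0$ whose coordinates, together with $1$, are linearly independent over $\QQ$. One more genericity condition is imposed in Lemma \ref{lem:e}. Put $\Lambda=\lambda_0+Q$, and declare $\lambda_0$ even. Then
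\begin{equation}\label{eq:generic}
C(\lambda)-C(\lambda')\notin\QQ\qquad\text{for distinct }\lambda,\lambda'\in\Lambda.
\end{equation}

By a \emph{lattice} we mean a non-spinorial weight module for Lusztig's quantum group over $R$ which is free of finite rank. Over $K$ such modules form a semisimple category $\cC_K$. We need three standard facts, valid for roots of unity of every order.
\begin{enumerate}
\item[(Q1)] Over $\CC$ and over $R$, $\Ext^i(\Delta(\lambda),\nabla(\mu))=0$ unless $i=0$ and $\lambda=\mu$, and tensor products of Weyl modules have Weyl filtrations \cite{Lu1,AP,Kan}. We use the usual consequences. Kernels of surjections between Weyl-filtered lattices are Weyl-filtered. Tilting modules and their morphisms lift to $R$. Every Weyl-filtered lattice embeds in a tilting lattice with Weyl-filtered cokernel.
\item[(Q2)] Every lattice is a quotient of a finite sum of lattices $\Delta_R(\lambda)\otimes\Delta_R(\mu)$ with $\lambda,\mu\in P^+$ (\cite[\S23.3, \S31.2]{Lu1}, for the root datum of $SO_{2n+1}$).
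\item[(Q3)] $\cC_{\zeta_0}$ has enough projectives, and they are injective \cite{Ne}. Hence they are tilting.
\end{enumerate}

Define $S(\lambda)$ and $\cP$ by
\[
\begin{array}{lll}
\kappa_0<0:& S(\lambda)=\Delta_R(\lambda),&\cP=\text{the projective objects of }\cC_{\zeta_0},\\
\kappa_0>0:& S(\lambda)=\nabla_R(\lambda),&\cP=\Tilt_{\zeta_0}.
\end{array}
\]
Let $\cQ$ be the exact braided monoidal category of lattices filtered by the $S(\lambda)$. Each $Y\in\cQ$ has a \emph{canonical filtration}, with $C(\lambda)/\kappa_0$ increasing from bottom to top. Its layers are sums of modules $S(\lambda)\otimes\gr_\lambda Y$ with one value of $C(\lambda)$. It is the intersection of $Y$ with a filtration of $Y_K$ by sums of isotypic components. The functors $\gr_\lambda$ are exact by (Q1).

Let $\cP_R\subset\cQ$ consist of the tilting lifts of objects of $\cP$, so that $\cP_R/t=\cP$. Objects of $\cP_R$ are projective in $\cQ$, and each object of $\cQ$ is a quotient of one of them with kernel in $\cQ$. For $\kappa_0>0$ this is dual to (Q1). For $\kappa_0<0$ it follows from (Q1), (Q3) and Nakayama's lemma.

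\section{The affine Lie superalgebras and their representations in families}

\subsection{Families}

Put $\gh_\pm=s^{\pm1}\g[s^{\pm1}]$ and $U_\pm=U(\gh_\pm)$, with parts $U_{\pm,r}$ of degree $r$. For a $\g$-module $E$, let $\widehat E$ be the induced $\gh\otimes R$-module of shifted level $\kappa$. Put $M_R(\lambda)=\widehat{E(\lambda)}$, $\one=M_R(0)$ and $V=M_R(\epsilon_1)$.

A \emph{family} is a graded $\gh\otimes R$-module $X=\bigoplus_{h\in\CC}X_h$ of shifted level $\kappa$, with $\operatorname{Re}h$ bounded below, such that each $X_h$ is $R$-free of finite rank and $L_0-h$ is nilpotent on $\overline{X_h}$. Let $\cF$ be the category of families that are free of finite rank over $U_-\otimes R$. Put $X^\circ=X/\gh_-X$.

Graded projective $U_-\otimes R$-modules are free, so $\cF$ is closed under extensions, summands and kernels of surjections. The lowest piece of $X\in\cF$ generates a sum of modules $M_R(\lambda)$, with quotient in $\cF$. So $\cF$ consists of the modules filtered by the $M_R(\lambda)$. As in $\cQ$, there is a canonical filtration with $C(\lambda)/\kappa_0$ increasing from bottom to top. The multiplicity spaces $\gr_\lambda X=\Hom_\g(E(\lambda),X^\circ)$ are exact in $X$. Each $X\in\cF$ is determined by finitely many elements of $R$, so it can be specialized at all levels in a small disc around $\kappa_0$.

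For finite-dimensional $E$, let $X(E,r)\in\cF$ be induced from the $\g[s]$-module $(U_+/U_{+,>r})\otimes E$. A $\g$-map from $E$ to a family, or to an object of $\KL_k$, extends to $X(E,r)$ when $r$ is large. In particular every object of $\KL_k$ is a quotient of some $\overline X$ with $X\in\cF$.

Finally, let $\cM$ be the category of finite sums of modules $\widehat{Z(\lambda)}$ with $\lambda\in\Lambda$. For these, finiteness of rank refers to each weight space for $\g$. By \eqref{eq:generic} the $\widehat{Z(\lambda)}$ are simple modulo $t$, and there are no morphisms between different ones.

\subsection{Tensor products}

Let $\Omega$ be the Casimir tensor of $\g$ and $\Phi$ the Drinfeld associator.

\begin{proposition}\label{prop:tensor}
$\cF$ is a braided monoidal category with a tensor product $\boxtimes$ that is exact in each variable, and $\cM$ is a module category over it. Over $K$ we have $\widehat E_1\boxtimes\widehat E_2=\widehat{E_1\otimes E_2}$, with associator $\Phi(\Omega_{12}/\kappa,\Omega_{23}/\kappa)$. At $t=0$ the tensor product and its constraints are the vertex algebraic ones of \cite{HLZ}, and they extend to all of $\KL_k$.
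\end{proposition}

\begin{proof}
\emph{Step 1: the tensor product.} We follow \cite{KL}. Take $X_1,\dots,X_d\in\cF$, except that $X_d$ may lie in $\cM$, and distinct points $z_1,\dots,z_d\in\CC$. Let $\Gamma$ consist of the $\g$-valued rational functions with poles only at the $z_i$ and $\infty$. It acts projectively on $N=\bigotimes_RX_i$ through expansions at the $z_i$. By the residue theorem, the cocycle is the restriction of the affine cocycle of $\g((s^{-1}))$ at the same level.

Let $\Gamma_-\subset\Gamma$ consist of the functions vanishing at $\infty$. By partial fractions it is a direct sum of $d$ copies of $\gh_-$. The $i$th copy acts on $X_i$ as $\gh_-$ and does not raise conformal weights in the other factors. Filtering by total conformal weight therefore gives
\begin{equation}\label{eq:free}
N\cong U(\Gamma_-)\otimes N^\circ,\qquad N^\circ=\textstyle\bigotimes_iX_i^\circ .
\end{equation}
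Let $J_r\subset U(\Gamma_-)$ be spanned by the products whose orders of vanishing at $\infty$ add up to at least $r$. An element of $\Gamma$ with a pole of order $m$ at $\infty$ maps $J_rN$ into $J_{r-m}N$. So $\gh$ acts continuously on $\widetilde N=\varprojlim N/J_rN$, and the Sugawara operator $L_0$ converges there. On $J_rN/J_{r+1}N\cong U_{-,r}\otimes N^\circ$ it acts by $r+\mathrm{Cas}/2\kappa$, where $\mathrm{Cas}$ is the Casimir operator of $N^\circ$.

Grouping the eigenvalues by their values at $t=0$ gives $\widetilde N=\prod_h\widetilde N_h$. This decomposition is holomorphic on a single disc, because $\mathrm{Cas}$ has finitely many eigenvalues. Put $[X_1,\dots,X_d]=\bigoplus_h\widetilde N_h$. This module is free over $U_-\otimes R$ on $N^\circ$. The construction commutes with specialization. It is exact in each $X_i$, since exact sequences of free $U(\Gamma_-)$-modules split.

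A $\Gamma$-map from $N$ to the completion $\prod_hX_h$ of a lower-bounded module $X$ sends $J_rN$ into conformal weights at least $r$ plus a constant. So it extends to $\widetilde N$, and comes from a unique homomorphism $[X_1,\dots,X_d]\to X$. For $d=2$ and $(z_1,z_2)=(1,0)$, such $\Gamma$-maps are the $P(1)$-intertwining maps, because the currents generate the vertex algebra (compare \cite{ZhL}). Hence $X_1\boxtimes X_2:=[X_1,X_2]$ is the vertex algebraic tensor product at each level in the disc. Its canonical intertwining operator $\cY$ has holomorphic components. The unit and braiding isomorphisms come, by the universal property, from the module vertex operator and from $\pm e^{L_{-1}}\cY(x_2,e^{\pi i})x_1$. So they are holomorphic too.

\emph{Step 2: levels without resonance.} Suppose no two of the finitely many numbers $C(\nu)/2\kappa$ in play differ by a non-zero integer. Then the modules in play are induced from $\g$-modules, and $\widehat E_1\boxtimes\widehat E_2=\widehat{E_1\otimes E_2}$. This holds on a punctured disc. For weights in $\Lambda$ it also holds at $t=0$, by \eqref{eq:generic}, so
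\begin{equation}\label{eq:verma}
X\boxtimes\widehat{Z(\lambda)}\cong\widehat{X^\circ\otimes Z(\lambda)}\in\cM\qquad(X\in\cF,\ \lambda\in\Lambda).
\end{equation}
Without resonance, the top level matrix coefficients of products and iterates of $\cY$ are the Frobenius series solutions of the Knizhnik-Zamolodchikov equation. They are related by $\Phi$, which satisfies the pentagon and hexagon identities \cite{Dr,KL}.

\emph{Step 3: associativity.} Take $(z_1,z_2)$ near a real point with $z_1>z_2>z_1-z_2>0$. Let $\pi_h$ be the projection onto the piece of degree $h$, and let $x'$ lie in the restricted dual of $X_1\boxtimes(X_2\boxtimes X_3)$. All terms of the series
\[
\sum_h\langle x',\cY(x_1,z_1)\pi_h\cY(x_2,z_2)x_3\rangle
\]
are holomorphic in $\kappa$ on one closed disc. Choose its boundary circle to avoid the countably many levels that are resonant or at which an induced module in play is reducible.

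On this circle, commuting with currents expresses the series as a finite combination of top level series, with coefficients rational in $z_1,z_2$ and continuous in $\kappa$. The top level series solve a non-resonant system with regular singularities, so they converge absolutely and uniformly on the circle. The maximum principle, applied to each term, gives uniform convergence on the whole disc.

The product is thus a $\Gamma$-map for the points $(z_1,z_2,0)$, and it defines a morphism
\[
[X_1,X_2,X_3]\to X_1\boxtimes(X_2\boxtimes X_3)
\]
over $R$. This is surjective at $t=0$. Indeed, a functional killing all products at $(z_1,z_2)$ kills their derivatives, by the $L_{-1}$-derivative property. It therefore kills all coefficients of their expansions, and these span. Both sides have the same character, so the morphism is an isomorphism.

The same argument applies to iterates. Composing gives an associator over $R$ which takes products to iterates at every level in the disc. This is the defining property of the associator in \cite{HLZ}. It implies naturality, also for morphisms defined only at $t=0$. The coherence identities follow from Step 2 by continuity.

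\emph{Step 4: all modules.} Write $N_i\in\KL_k$ as the quotient of $\overline X_i$, with $X_i\in\cF$, by the images of a set of maps from other such reductions. The quotient of $\overline X_1\boxtimes\overline X_2$ by the images of the induced maps has the universal property of $N_1\boxtimes N_2$. Products and iterates for the $N_i$ are images of those for the $\overline X_i$, so they converge. The constraints descend by naturality, and so do the coherence identities.
\end{proof}

For $\lambda\in\Lambda$ and $X\in\cF$, define
\[
H_\lambda(X)=\bigoplus_{\beta\in Q}H_\lambda(X)_\beta,\qquad H_\lambda(X)_\beta=\Hom\bigl(\widehat{Z(\lambda+\beta)},\,X\boxtimes\widehat{Z(\lambda)}\bigr).
\]
By \eqref{eq:verma}, $H_\lambda$ is exact, and $H_\lambda(X)$ is $R$-free with the same character as $X^\circ$. Associativity gives
\begin{equation}\label{eq:dyn}
H_\lambda(X\boxtimes X')=\bigoplus_\beta H_{\lambda+\beta}(X)\otimes H_\lambda(X')_\beta .
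\end{equation}
The same definitions make sense at $t=0$ and over $K$.

\begin{lemma}\label{lem:faithful}
Let $X,X'\in\cF$. If $f:\overline X\to\overline{X'}$ is non-zero, then $H_\lambda(f)\neq0$. Consequently, a morphism $f:X_K\to X'_K$ maps $X$ into $X'$ if and only if $H_\lambda(f)$ maps $H_\lambda(X)$ into $H_\lambda(X')$.
\end{lemma}

\begin{proof}
Expansion at $\infty$ is injective on $\Gamma_-$, so $\bigcap_rJ_r=0$ by the Poincar\'e-Birkhoff-Witt theorem. By \eqref{eq:free} at $t=0$, the map $N\to\widetilde N$ is injective. So $\cY(f(x),1)z\neq0$ whenever $f(x)$ and $z$ are non-zero, which shows $f\boxtimes\mathrm{id}\neq0$. For the second claim, write $f=t^mf_0$ with $f_0$ integral and non-zero modulo $t$, and apply the first claim to $f_0$.
\end{proof}

\subsection{Levels with $\zeta_0^4=1$}

These are the levels $\kappa_0=\pm1/u$ with $u\in\ZZ_{>0}$, and they need one extra input. For vacuum modules, compare \cite{GK}.

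\begin{lemma}\label{lem:jantzen}
If $\zeta_0^2=1$, every $M_k(\lambda)$ is simple. If $\zeta_0^2=-1$, there is a non-zero homomorphism $\phi:\overline\one\to\overline V$ when $\kappa_0<0$, and $\phi:\overline V\to\overline\one$ when $\kappa_0>0$.
\end{lemma}

\begin{proof}
For $E$ in category $\mathcal O$ of $\g$, the action of $U_+$ maps the degree $r$ part of $\widehat E$ to $\Hom(U_{+,r},E)\otimes R$. On each weight space this is a square matrix. Its determinant is a polynomial in $\kappa$ whose leading coefficient is a non-zero constant, and it is multiplicative in exact sequences of $E$. For $E=E(\lambda)$, the kernel at $t=0$ is the maximal proper submodule of $M_k(\lambda)$.

For $E=Z(\lambda)$ the determinant is, up to a non-zero constant, the product of those factors of the Kac-Kazhdan determinant \cite{Ka} that involve $\kappa$. Put $x=\lambda+\rho$. Apart from powers of $\kappa$, these factors are
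\[
2(x,\alpha)+2m\kappa-N(\alpha,\alpha),
\]
for real roots $\alpha+m\delta$ with $m>0$, and integers $N>0$. Here $N$ is odd if the root is odd, and even roots that are twice an odd root are omitted. The multiplicities of a factor are given by the character of the affine Verma module whose highest weight is lowered by $N(\alpha+m\delta)$.

By \eqref{eq:weyl}, the orders of the determinants for $E(\lambda)$ therefore have generating series $\sum\widehat\chi(x-N\alpha)$, summed over the factors that vanish at $\kappa_0$. Here $\widehat\chi(\sigma(\mu+\rho))=\sgn(\sigma)\,\ch\,M_k(\mu)$ for $\mu\in P^+$, and $\widehat\chi$ vanishes on walls.

For $\osp$, rewrite a shift by $N\cdot2\epsilon_i$ as a shift by $2N\cdot\epsilon_i$. The sum then runs over triples $(\alpha,N,j)$, where $\alpha$ is a root of $B_n$, $N>0$, $j$ is a non-zero integer with the sign of $\kappa_0$, and $N-j=\langle x,\alpha^\vee\rangle$. Each triple occurs at most once, as follows.
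\begin{itemize}
\item For long $\alpha$ we have $j=m\kappa_0$, and all $j$ occur.
\item For short $\alpha$ and $\so$ we have $j=2m\kappa_0$. All even $j$ occur, and the odd ones occur exactly when $u$ is even.
\item For short $\alpha$ and $\osp$, the odd roots give all even $j$. The roots $2\alpha+m\delta$ with $m$ odd have $j=m\kappa_0$. They give all odd $j$ if $u$ is odd, and nothing otherwise.
\end{itemize}
So all triples occur if $\zeta_0^2=1$, while for $\zeta_0^2=-1$ those with $\alpha$ short and $j$ odd are missing.

The reflection in $\alpha$ sends $x-N\alpha$ to $x+j\alpha$. Hence the involution sending $(\alpha,N,j)$ to $(\alpha,-j,-N)$ if $\kappa_0<0$, and to $(-\alpha,j,N)$ if $\kappa_0>0$, reverses the signs of the terms. For $\zeta_0^2=1$ the sum is zero, so $M_k(\lambda)$ is simple. For $\zeta_0^2=-1$ what remains are the terms with $\alpha$ short and $N$ odd.

Let $\zeta_0^2=-1$ and $\kappa_0<0$, and take $\lambda=\epsilon_1$. A term $\pm\ch\,M_k(0)$ must change the first coordinate $n+\frac12$ of $x$ to $\pm(n-\frac12)$. Then $N=1$ or $N=2n$, and only $N=1$ is odd. So $M_k(\epsilon_1)$ is reducible. A singular vector has larger conformal weight, hence smaller $C$, so it has weight $0$.

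If $\kappa_0>0$, take $\lambda=0$. The same count shows that $\ch\,M_k(\epsilon_1)$ has coefficient $1$, and all other terms start in higher conformal weight. So the maximal submodule of $M_k(0)$ starts with a singular vector of weight $\epsilon_1$.
\end{proof}

\section{Braidings on tensor powers of the vector module}

Put $S=S(\epsilon_1)$ and $a=\zeta^2$, and write $\cF_K$ for the generic fiber of $\cF$. We suppress associators. Both $S_K$ and $V_K$ are self-dual, the latter by Theorem \ref{thm:irr}. On each side choose an evaluation $\ev$ over $K$, with its coevaluation $\coev$. The operator $e=\coev\circ\ev$ does not depend on the choice. The self-braiding $c$ has eigenvalues $a$, $-a^{-1}$, $a^{-2n}$, and
\begin{equation}\label{eq:bmw}
c-c^{-1}=(a-a^{-1})(1-e),\qquad\ev\circ\coev=1+\frac{a^{2n}-a^{-2n}}{a-a^{-1}}\in R\setminus\{0\}.
\end{equation}
These relations are standard for $S_K$, and they hold for $V_K$ by Theorem \ref{thm:irr}. A \emph{tangle} is a morphism between even tensor powers built from $c^{\pm1}$, $\ev$ and $\coev$.

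\begin{lemma}\label{lem:theta}
For any choice of evaluations, there is a braided tensor equivalence $\Theta:\cC_K\to\cF_K$ sending $S_K^{\otimes d}$ to $V_K^{\boxtimes d}$ for even $d$, and each tangle to the same tangle.
\end{lemma}

\begin{proof}
On either side, a $K$-linear relation among tangles holds if and only if it holds at all irrational levels near $\kappa_0$. By Theorem \ref{thm:irr} the relations are the same on both sides, since rescaling $\ev$ multiplies all tangles with a given source and target by the same factor. Tangles span the morphism spaces between even powers of $S_K$, because they do so at $\zeta=1$ by the first fundamental theorem for $O_{2n+1}$. The morphism spaces on the two sides have equal dimensions. So the subcategories of even powers are equivalent. Every simple object is a summand of an even power, and we pass to additive idempotent completions.
\end{proof}

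\subsection{Path bases}

Let $\Xi=\{0,\pm\epsilon_1,\dots,\pm\epsilon_n\}$. A \emph{path} from $\lambda\in\Lambda$ is a sequence $p=(\mu_1,\dots,\mu_d)\in\Xi^d$, with vertices $\lambda^j=\lambda+\mu_1+\dots+\mu_j$. Each $H_\lambda(V)_\mu$ with $\mu\in\Xi$ has rank one. So by \eqref{eq:dyn}, $H_\lambda(V^{\boxtimes d})$ has an $R$-basis indexed by paths. We number the tensor factors outward from the Verma module. The paths with a given sum $\beta$ span a \emph{block}.

The braidings $c_i$ and the operators $e_i$ act on steps $i$ and $i+1$, by matrices depending only on $\lambda^{i-1}$. Let $D_j$ be $q^{-C(\lambda)}$ times the twist $e^{2\pi iL_0}$ of $V^{\boxtimes j}\boxtimes\widehat{Z(\lambda)}$. It is diagonal, with eigenvalue $q^{C(\lambda^j)-C(\lambda)}$ on $p$. By \eqref{eq:generic}, these eigenvalues separate paths even modulo $t$.

On the quantum side, use Verma modules over $K$. We read $\zeta^{2(\lambda_0,\alpha)}$ as $q^{(\lambda_0,\alpha)}$ in their highest weights. Singular vectors in the tensor product of $Y_K$ with a Verma module are determined by their leading terms in $Y_K$. So the analogue of $H_\lambda(Y_K)$ is $Y_K$ itself, with its weight grading. The analogue of \eqref{eq:dyn} is the fusion operator $J(\lambda)$ on $Y_K\otimes Y'_K$ \cite{EV}. It is unitriangular with respect to the weight of $Y'$.

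We use the equation of \cite{ABRR} (see also \cite{ES}). It says that $J(\lambda)$ conjugates the diagonal operator given by the twist of the intermediate Verma module into the product of that operator with a quasi-$R$-matrix. The quasi-$R$-matrix preserves lattices \cite[\S24.1]{Lu1}. Solving for $J(\lambda)$ recursively only requires dividing by differences of twist eigenvalues, and these are units by \eqref{eq:generic}. So $J(\lambda)$ is an automorphism of $Y\otimes Y'$ for all lattices $Y,Y'$.

Thus $S^{\otimes d}$ also has an $R$-basis of paths from $\lambda$, with operators $c_i$, $e_i$, $D_j$. The $D_j$ have the same eigenvalues as before. In the monomial basis of $S^{\otimes d}$, the same equation shows that $c_i$ and $D_j$ have entries that are Laurent polynomials in $\zeta$ and the $q^{2(\lambda,\epsilon_i)}$.

On either side, let $\ev_\mu$ and $\coev_\mu$ be the coordinates of $\ev$ and $\coev$ on the path $(\mu,-\mu)$ from $\lambda$. Then $e$ has entries $e_{\mu\mu'}=\coev_\mu\ev_{\mu'}$ on the block $\beta=0$, and vanishes on the other blocks. Define $\eta:\Xi\to\ZZ$ to be zero, except that
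\[
\eta(0)=-\sgn\kappa_0\qquad\text{if }\zeta_0^2=-1 .
\]

\begin{lemma}\label{lem:quantum}
On the quantum side, for every $\lambda\in\Lambda$:
\begin{enumerate}
\item If $p=(\mu,\mu')$ and $p'=(\mu',\mu)$ with $\mu\neq\pm\mu'$, then $c_{pp'}c_{p'p}$ is a unit.
\item With $\ev$ suitably scaled, independently of $\lambda$, we have $\ord\ev_\mu=-\ord\coev_\mu=\eta(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The block of $p$ is spanned by $p$ and $p'$, and on it $c-c^{-1}=a-a^{-1}$. Let $B_1$ be the double braiding of the first factor with the Verma module. Then $B_1$ and $B_2=cB_1c$ are the diagonal operators $D_1$ and $D_2D_1^{-1}$, divided by the twist of $S$. Put $y=B_1(p)/B_2(p)$. The relation $cB_1=B_2c^{-1}$ gives $c_{pp}=(a-a^{-1})/(1-y)$, and the quadratic relation gives
\[
c_{pp'}c_{p'p}=\frac{(1-a^2y)(1-a^{-2}y)}{(1-y)^2}.
\]
Modulo $t$, $y$ is $q^{2(\lambda_0,\mu-\mu')}$ times a root of unity, so it is not a root of unity. This proves part 1.

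The evaluation and coevaluation between $S$ and its dual lattice $S^*$ preserve lattices. In path bases, the zigzag identity says that each coordinate of one is inverse to a coordinate of the other. So all these coordinates are units. It remains to find the orders of the isomorphism $S_K\to S^*_K$ on weight spaces. The invariant form on $\Delta_R(\epsilon_1)$ can be scaled to be a unit on the weights $\pm\epsilon_i$. It is then a unit times $\zeta+\zeta^{-1}$ on the zero weight space. On $\nabla_R(\epsilon_1)$ the orders are the opposite ones. Since $\ord(\zeta+\zeta^{-1})$ is $1$ if $\zeta_0^2=-1$ and $0$ otherwise, part 2 follows.
\end{proof}

Any two paths in a block are connected by moves of two kinds. One exchanges adjacent steps $\mu\neq\pm\mu'$. The other replaces adjacent steps $(\mu,-\mu)$ by $(\mu',-\mu')$. By Lemma \ref{lem:quantum}, each move has a non-zero matrix entry in some $c_i$ or $e_i$. By \eqref{eq:bmw}, $e_i$ is a polynomial in $c_i^{\pm1}$ over $K$. So each quantum block is absolutely irreducible over $K$ under the $c_i$ and $D_j$.

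\subsection{Comparison of the affine and quantum braidings}

Write $H=H_{\lambda_0}$.

\begin{lemma}\label{lem:psi}
For every $d$ there is an isomorphism $\psi_d:H(V^{\boxtimes d})_K\to S_K^{\otimes d}$ commuting with all $c_i$ and $D_j$. It is diagonal in the path bases and unique up to a scalar on each block.
\end{lemma}

\begin{proof}
By irreducibility, and because the $D_j$ separate paths, it suffices to show that each word in the $c_i$ and $D_j$ has the same trace on corresponding blocks. We let both $\hbar=1/\kappa$ and the highest weight $\lambda$ vary.

On the affine side, identify multiplicity spaces with the coinvariants of $E(\epsilon_1)^{\otimes d}\otimes Z(\lambda)$ for the negative nilpotent subalgebra of $\g$. These coinvariants form a copy of $E(\epsilon_1)^{\otimes d}$, on which the $\Omega_{ij}$ act by matrices polynomial in $\lambda$. By Proposition \ref{prop:tensor}, our operators are built from permutations, exponentials and $\Phi$, evaluated on the $\hbar\Omega_{ij}$. So the trace is meromorphic in $\hbar\in\CC$ and regular at $\hbar=0$, with Taylor coefficients polynomial in $\lambda$. The quantum trace has the same properties, being a Laurent polynomial in $\zeta$ and the $q^{2(\lambda,\epsilon_i)}$.

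Now let $\lambda\in2Q$ be dominant and far from the walls. On both sides, the multiplicity spaces in question do not change when the Verma module is replaced by its finite-dimensional quotient. So the traces agree for $\hbar\notin\QQ$ by Theorem \ref{thm:irr}. These $\lambda$ are Zariski dense, so the Taylor coefficients agree for all $\lambda$. Take $\lambda=\lambda_0$ and continue in $\hbar$ to $1/\kappa_0$.
\end{proof}

Diagonal conjugation does not change $c_{pp'}c_{p'p}$ or $e_{\mu\mu}$, and every $\lambda\in\Lambda$ lies on a path from $\lambda_0$. So these quantities are units on the affine side too, at every $\lambda\in\Lambda$.

\begin{lemma}\label{lem:e}
If $\lambda_0$ avoids countably many proper analytic subsets, then on the affine side $\ord e_{\mu\mu'}=\eta(\mu')-\eta(\mu)$ at every $\lambda\in\Lambda$.
\end{lemma}

\begin{proof}
Put $w(\mu)=\ord\ev_\mu$. Since $e_{\mu\mu}$ is a unit, $\ord\coev_\mu=-w(\mu)$ and $\ord e_{\mu\mu'}=w(\mu')-w(\mu)$. We must show that $w-\eta$ is constant. If $e$ is integral, then $w$ is constant.

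\emph{Case $\zeta_0^4\neq1$.} Here $a-a^{-1}$ is a unit, so $e$ is integral by \eqref{eq:bmw}.

\emph{Case $\zeta_0^2=1$.} Now $te$ is integral, and $(te)^2\equiv0$ modulo $t$, by \eqref{eq:bmw}. By Lemma \ref{lem:jantzen}, $\overline{V\boxtimes V}$ has three composition factors, pairwise non-isomorphic. So it has no non-zero endomorphism of square zero. Hence $te\equiv0$ modulo $t$, and $e$ is integral.

\emph{Case $\zeta_0^2=-1$.} Again $te$ is integral, so the values of $w$ differ by at most $1$.

We first show that $w$ is constant on $\Xi\setminus\{0\}$. Put $x=\lambda+\rho$. Let $\tau_\beta(x)$ be the trace of a fixed word in $\Omega_{12},\Omega_{23}$ on the multiplicity space of $Z(\lambda+\beta)$ in $E(\epsilon_1)^{\otimes2}\otimes Z(\lambda)$. It is polynomial in $x$. The traces of the word on the weight spaces of $E(\epsilon_1)^{\otimes2}\otimes E$ are additive in $E$. So for dominant integral $\lambda$ far from the walls, \eqref{eq:weyl} gives
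\[
\sum_\beta\tau_\beta(x)\,\ch\,E(\lambda+\beta)=\sum_{\sigma,\beta}\sgn(\sigma)\,\tau_\beta(\sigma x)\,\ch\,Z(\sigma x+\beta-\rho).
\]
Comparing coefficients of Verma characters shows that $\tau_0(\sigma x)=\tau_0(x)$ for these $x$, hence for all $x$.

Now let $\lambda\in\Lambda$. On the block $\beta=0$, the operator $\Omega_{23}$ is diagonal in the path basis with distinct eigenvalues, and the eigenvalue of the path $(\mu,-\mu)$ depends only on $(x,\mu)$ and $(\mu,\mu)$. The operator $e$ is a polynomial in $\Omega_{12}$ conjugated by $\Phi$, and all its entries are non-zero. So the pair $(\Omega_{12},\Omega_{23})$ is irreducible. By the equality of traces, the pairs for $x$ and $\sigma x$ are conjugate by a matrix independent of $\kappa$. This matrix takes the path of $\mu$ to a multiple of the path of $\sigma\mu$. Therefore $\ord e_{0,\mu}$ at $x$ equals $\ord e_{0,\sigma\mu}$ at $\sigma x$.

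The entry $e_{0,\mu}$ is meromorphic in $(\kappa,x)$. So its order along $\kappa=\kappa_0$ is constant for $x$ outside a proper analytic subset. We require all points of $W(\Lambda+\rho)$ to avoid these subsets. Then $w(\sigma\mu)=w(\mu)$, as claimed.

Suppose $\kappa_0<0$. Scale $\ev$ to be integral and non-zero modulo $t$. Then $\min w=0$ by Lemma \ref{lem:faithful}. With $\phi$ as in Lemma \ref{lem:jantzen}, the map $\overline\ev\circ(\mathrm{id}\boxtimes\phi):\overline V\to\overline\one$ is zero, since $\overline V$ is generated in negative conformal weight. But $H_\lambda(\phi)$ is non-zero by Lemma \ref{lem:faithful}, so its image is the line of the step $0$. Hence $w(0)>0$. It follows that $w(0)=1$ and $w(\pm\epsilon_i)=0$.

Suppose $\kappa_0>0$. Scale $\coev$ to be integral and non-zero modulo $t$, so that $\max w=0$. The map $(\mathrm{id}\boxtimes\phi)\circ\overline\coev:\overline\one\to\overline V$ is zero, since $\overline V$ has only positive conformal weights. As before, $\ord\coev_0>0$. So $w(0)=-1$ and $w(\pm\epsilon_i)=0$.
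\end{proof}

We now scale the affine evaluation so that $\ord\ev_\mu=\eta(\mu)$ at $\lambda_0$, scale the quantum one as in Lemma \ref{lem:quantum}, and fix $\Theta$ accordingly.

\begin{proposition}\label{prop:psi}
There is a natural isomorphism $\psi:H(\Theta Y)\to Y$ for $Y\in\cC_K$, preserving weights, such that $\psi(H(V^{\boxtimes d}))=S^{\otimes d}$ for all even $d$.
\end{proposition}

\begin{proof}
For a move of the first kind, the two entries of $c_i$ are integral and their product is a unit. So they are units on both sides. For a move of the second kind, the entries of $e_i$ have equal orders on the two sides, by Lemmas \ref{lem:quantum} and \ref{lem:e}. Hence the diagonal entries of $\psi_d$ have constant order on each block.

We normalize $\psi_d$ by induction on even $d$, starting with $\psi_0=\mathrm{id}$. Let $\varepsilon$ be the evaluation on the first two factors. On a block that does not occur in length $d-2$, choose $\psi_d$ of order zero.

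On a block that does occur, $\varepsilon$ identifies the image of $e_1$ with the corresponding block of length $d-2$. This identification respects the operators $c_i$ with $i\geq3$ and $D_j$ with $j\geq2$. By Schur's lemma we can scale $\psi_d$ so that $\varepsilon\psi_d=\psi_{d-2}\varepsilon$. The entries of $\varepsilon$ have the same orders $\eta(\mu)$ on both sides, so again $\psi_d$ has order zero.

The $\psi_d$ now commute with braidings and with $\varepsilon$, hence with evaluations in all positions. They also commute with $e_i=\coev\circ\ev$, and $\ev$ is surjective over $K$, so they commute with coevaluations. Thus they are natural for all tangles, and extend to sums and summands.
\end{proof}

Since $\psi$ preserves characters, $\Theta(S(\lambda)_K)\cong M_R(\lambda)_K$.

\section{Kazhdan-Lusztig correspondences}

\subsection{The correspondence over $R$}

\begin{theorem}\label{thm:R}
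$\Theta$ restricts to an equivalence $G:\cQ\to\cF$ of exact braided monoidal categories, with $G(S(\lambda))\cong M_R(\lambda)$.
\end{theorem}

\begin{proof}
Consider pairs $(Y,X)$ with $Y\in\cQ$, $X\in\cF$ and $X_K=\Theta(Y_K)$. Call a submodule $Z\subset Y_K$ \emph{allowed} if $Y'=Y\cap Z$ and $Y/Y'$ lie in $\cQ$, while $X'=X\cap\Theta Z$ and $X/X'$ lie in $\cF$. Let $\cG$ be the smallest class of pairs that contains $(S^{\otimes d},V^{\boxtimes d})$ for even $d$, and is closed under isomorphisms, direct sums, and passing to $(Y',X')$ or $(Y/Y',X/X')$ for allowed $Z$.

Both tensor products are exact, so $\cG$ is closed under tensor products. Since $H$ is exact, Proposition \ref{prop:psi} gives $\psi(H(X))=Y$ for all $(Y,X)\in\cG$. By Lemma \ref{lem:faithful}, $\Theta$ therefore restricts to a bijection
\begin{equation}\label{eq:hom}
\Hom(Y_1,Y_2)\cong\Hom(X_1,X_2)\qquad\text{for }(Y_i,X_i)\in\cG .
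\end{equation}
In particular $Y$ determines $X$, and $\cG$ is closed under summands.

\emph{Every $Y\in\cQ$ occurs in $\cG$.} The canonical filtrations on the two sides correspond under $\Theta$, so their terms are allowed. Every $\lambda$ occurs in an even tensor power. Taking a summand of a layer, we get $(S(\lambda),M_R(\lambda))\in\cG$. It follows that a morphism $f$ between lattices occurring in $\cG$ has the same matrices $\gr_\lambda f$ as $\Theta f$.

We use the following observation, valid in both $\cQ$ and $\cF$. If every $\gr_\lambda f$ has torsion-free cokernel, then the kernel, image and cokernel of $f$ lie in the category. This is clear for a single layer. In general, apply the snake lemma to the bottom layer and the quotient by it, and use induction. The connecting map vanishes, because it goes between torsion-free modules whose generic fibers have no common constituent.

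Let $\kappa_0<0$ and $Y\in\cQ$. Applying (Q2) twice, write $Y$ as the cokernel of a map $f$ between sums of lattices $S(\lambda)\otimes S(\mu)$. These sums occur in $\cG$. By (Q1) the image and kernel of $f$ lie in $\cQ$, so $\gr_\lambda f$ has the free cokernel $\gr_\lambda Y$. The observation applied to $\Theta f$ shows that the generic image of $f$ is allowed. So $Y$ occurs in $\cG$.

If $\kappa_0>0$, dualize such a presentation of $Y^*$. This writes $Y$ as the kernel of a map $f$ between sums of lattices $S(\lambda)\otimes S(\mu)$. The matrices $\gr_\lambda f$ are transposes of matrices with torsion-free cokernel, so they have torsion-free cokernel too. Again the observation shows that $Y$ occurs in $\cG$.

We obtain a fully faithful braided monoidal functor $G:\cQ\to\cF$. It is exact, because it preserves the matrices $\gr_\lambda f$.

\emph{$G$ is essentially surjective.} If $T$ is a tilting lattice, then so is $T^*$, and $G(T^*)$ is dual to $G(T)$.

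Let $\kappa_0<0$. Then $\one$ lies at the top of canonical filtrations, so $\Hom(X,\one)=(\gr_0X)^*$ is exact in $X\in\cF$. Hence $\Hom(X,GT)=\Hom(GT^*\boxtimes X,\one)$ is exact, that is, $GT$ is injective in $\cF$. For $Y'\in\cQ$ choose an exact sequence $0\to Y'\to T\to Y''\to0$ in $\cQ$ with $T$ tilting. Then $\Ext^1(Y,Y')$ is the cokernel of $\Hom(Y,T)\to\Hom(Y,Y'')$, and the same holds after applying $G$. So $G$ is bijective on $\Ext^1$.

If $\kappa_0>0$, then $\Hom(\one,X)=\gr_0X$ is exact, so $GT$ is projective in $\cF$. The dual argument shows again that $G$ is bijective on $\Ext^1$.

In both cases the image of $G$ contains all $M_R(\lambda)$ and is closed under extensions, so it is all of $\cF$.
\end{proof}

\subsection{Specialization}

Let $\KL_k^\infty$ be the abelian category of modules that are unions of objects of $\KL_k$.

\begin{proposition}\label{prop:proj}
The modules $\overline{GP}$, for $P\in\cP_R$, are projective in $\KL_k^\infty$, and every object of $\KL_k$ is a quotient of one of them. The functor $G$ reduces to a fully faithful braided functor $\overline G:\cP\to\KL_k$ preserving tensor products.
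\end{proposition}

\begin{proof}
By Theorem \ref{thm:R}, $GP$ is projective in $\cF$, and every object of $\cF$ is a quotient of some $GP$. So every object of $\KL_k$ is a quotient of some $\overline{GP}$.

Let $N\to\overline{GP}$ be a surjection in $\KL_k^\infty$. Choose a finite-dimensional $\g$-submodule $E\subset N$ whose image generates $\overline{GP}$. Lift $E\to\overline{GP}$ to a $\g$-map $E\to GP$. For large $r$ we get compatible maps from $X(E,r)$ to $N$ and to $GP$. The second is surjective by Nakayama's lemma, so it splits. Hence $N\to\overline{GP}$ splits, and $\overline{GP}$ is projective.

Given $X\in\cF$ and a map $\overline{GP}\to\overline X$, the pullback $GP\times_{\overline X}X$ is an extension of $GP$ by $tX\cong X$. It splits, so the map lifts to $GP\to X$. Thus $\Hom(\overline{GP},\overline X)=\Hom(GP,X)/t$, and $\overline G$ is fully faithful. It preserves tensor products and constraints by Proposition \ref{prop:tensor}.
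\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:irr} we may assume the level is rational. The monoidal structure is given by Proposition \ref{prop:tensor}. By Proposition \ref{prop:proj}, $\overline G(\cP)$ is a family of finitely generated projective generators of $\KL_k^\infty$. So $N\mapsto\Hom(\overline G(-),N)$ identifies $\KL_k^\infty$ with all $\cP$-modules, and $\KL_k$ with the finitely generated ones.

By Step 4 of Proposition \ref{prop:tensor}, the tensor product and its constraints are computed from projective presentations, so they are determined by those of $\cP$. Applying $G$ to a presentation of $S(\lambda)$ by objects of $\cP_R$ shows that $M_k(\lambda)$ corresponds to $\Hom(-,\overline{S(\lambda)})$.

Let $\kappa_0<0$. Then $\cC_{\zeta_0}$ is also the category of finitely generated $\cP$-modules, and its tensor product is also computed from projective presentations. This gives an equivalence $\cC_{\zeta_0}\cong\KL_k$ compatible with tensor products, associativity and braiding. Such an equivalence is automatically compatible with units. It sends $\Delta(\lambda)$ to $M_k(\lambda)$, which proves part 1.

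Let $\kappa_0>0$. Then $\cP=\Tilt_{\zeta_0}$ is idempotent complete, so $\overline G(\cP)$ contains all projectives of $\KL_k$. The module $\overline G(T(\lambda))$ is indecomposable and surjects onto $M_k(\lambda)$, so it is the projective cover of $L_k(\lambda)$. Projectives are rigid because tilting modules are. Conversely, the unit is projective and $\boxtimes$ is right exact, so $\Hom(N,-)=\Hom(V_k,N^*\boxtimes-)$ preserves surjections whenever $N$ is rigid. This proves part 2.

For part 3, restrict a $\Tilt_{\zeta_0}$-module to the projective objects of $\cC_{\zeta_0}$, using (Q3). Restriction is exact, preserves colimits, and sends $\Hom(-,Y)$ to $Y$ for every $Y\in\cC_{\zeta_0}$. So it gives an exact functor $\KL_k\to\cC_{\zeta_0}$ sending $M_k(\lambda)$ to $\nabla(\lambda)$. It extends the inclusion of $\Tilt_{\zeta_0}$, hence is braided monoidal. It is essentially surjective because every object of $\cC_{\zeta_0}$ has a projective presentation.

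If $\zeta_0^2=1$, then $\cC_{\zeta_0}$ is semisimple \cite[\S33.2]{Lu1}, and the functor is an equivalence. If $\KL_k$ is rigid, all its objects are projective, so $\KL_k$ and then $\cC_{\zeta_0}$ are semisimple. This fails when $\zeta_0^2$ has order $m>1$. Indeed, for $\lambda=m(\epsilon_1+\dots+\epsilon_n)$, the lowering operator of the short simple root sends the highest weight vector of $\Delta(\lambda)$ to a non-zero singular vector.
\end{proof}

Corollary \ref{cor:main} follows, since its hypotheses allow the same $\zeta$ and the same $\cP$ for both algebras.

\section{Simple quotients and mixed kernel VOAs}

In this section $\kappa_0>0$. The link between submodules of the unit and tensor ideals used below follows the idea of \cite{Co}.

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $I\subset V_k$ be the maximal ideal, and $\cN$ the tensor ideal of negligible morphisms in $\Tilt_{\zeta_0}$. A map $f:T\to\one$ is negligible exactly when it is not a split surjection. This holds exactly when $\overline Gf$ has image in $I$. So $I$ is the sum of the images of these maps $\overline Gf$.

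For a module $N$, let $IN$ be the span of the modes of $I$ applied to $N$. It is the sum of the images of the maps $\overline Gf\boxtimes\mathrm{id}_N$. By projectivity, $\Hom(\overline GT',I\,\overline GT)$ is spanned by the morphisms
\[
(f\otimes\mathrm{id}_T)\circ g,\qquad f\in\cN(T'',\one),\quad g:T'\to T''\otimes T .
\]
All of these are negligible. Conversely, a negligible map $T'\to T$ has this form, with $f:T'\otimes T^*\to\one$ its adjoint and $g$ a coevaluation. Hence
\[
\Hom(\overline GT'/I\,\overline GT',\ \overline GT/I\,\overline GT)=\Hom(T',T)/\cN(T',T).
\]

The modules $\overline GT/I\,\overline GT$ are projective generators for $L_k$-modules. So the $L_k$-modules in $\KL_k$ are the finitely generated modules over $\overline{\Tilt}_{\zeta_0}$. This category is semisimple, and its simple objects are the $T(\lambda)$ of non-zero dimension \cite{EO}. It is therefore equivalent to its own category of finitely generated modules. A non-zero simple quotient of $\overline GT(\lambda)$ is $L_k(\lambda)$, which identifies the labels.

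Finally, the tensor product of two $L_k$-modules over $V_k$ is killed by $I$, so it is their tensor product over $L_k$. Right exactness of $\boxtimes$ shows that $N\mapsto N/IN$ is braided monoidal. So the equivalence is braided monoidal.
\end{proof}

\begin{corollary}\label{cor:kernel}
Let $\kappa=2k+2n+1$ and $\kappa'=\ell+2n-1$ be positive rational numbers such that $1/\kappa+1/\kappa'$ is an odd integer, and let $\zeta^2=-e^{\pi i/\kappa}$. Then
\[
\bigoplus_{\lambda\in P^+,\ \dim T(\lambda)\neq0}L_k^{\osp}(\lambda)\otimes L_\ell^{\so}(\lambda),
\]
where $\dim$ is the quantum dimension in $\cC_\zeta$, is a simple conformal vertex superalgebra extending $L_k(\osp)\otimes L_\ell(\so)$.
\end{corollary}

\begin{proof}
The quantum parameters of the two factors can be taken to be $\zeta$ and $\zeta^{-1}$. The bar involution identifies $\Tilt_{\zeta^{-1}}$ with $\Tilt_\zeta$ with its braiding reversed, and it preserves labels. So Theorem \ref{thm:simple} gives a braid-reversed equivalence between the two semisimple rigid categories of modules. Their simple objects are self-dual.

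By \cite[Theorem 6.1]{CMY}, such an equivalence yields the stated extension under two conditions. First, there must be no non-zero odd homomorphisms between simple objects. This holds because parity is determined by weight. Second, intertwining operators on simple modules for the tensor product algebra must have images of finite length in direct sums of simple modules. This follows from $C_1$-cofiniteness, as in \cite[Lemma 6.3]{CMY}.
\end{proof}

\end{document}
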